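\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumerate}
\usepackage[british]{babel}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{claim}{Claim}[theorem]
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathcal{T}}
\title{Linear independent sets in forest-free graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
    We prove that, for every forest $F$, graphs of bounded clique number with no induced copy of $F$ have independent sets of linear size. This consequence of the Gy\'arf\'as--Sumner conjecture was left open by Nguyen--Scott--Seymour and Bierbaumer--Buci\'c, whose bounds for $n$-vertex graphs are respectively $n^{1-o(1)}$ and $n/\operatorname{polylog}n$. We deduce the fractional Gy\'arf\'as--Sumner conjecture: such graphs have bounded fractional chromatic number. Their chromatic number is $O(\log n)$. The proof is elementary and effective, and it is enough to exclude the induced copies of $F$ that are rainbow in a given proper colouring.
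\end{abstract}
\maketitle

\section{Introduction}
A central aim of structural graph theory is to determine which induced subgraphs are forced by large chromatic number. One cannot hope to force a cycle in the absence of large cliques, since Erd\H{o}s \cite{erdos} constructed graphs whose girth and chromatic number are both arbitrarily large. Gy\'arf\'as \cite{gyarfas} and Sumner \cite{sumner} conjectured that every graph without cycles is forced. Say that a graph is \textit{$F$-free} if it has no induced subgraph isomorphic to $F$. The \textit{Gy\'arf\'as--Sumner conjecture} states that, for every forest $F$, the chromatic number $\chi(G)$ of an $F$-free graph $G$ is bounded by a function of its clique number $\omega(G)$. It is known for some special trees, including trees of radius two \cite{kiersteadpenrice} and subdivided stars \cite{scott}; see \cite{survey} for a survey.

A graph with few colours has a large colour class. The conjecture therefore predicts that $F$-free graphs of bounded clique number have \textit{linear independent sets}, that is, independent sets containing a fixed positive proportion of the vertices. This prediction was singled out as an open problem by Nguyen, Scott, and Seymour \cite{nss}. They prove it for a class of trees called \textit{multibrooms}, and for an arbitrary forest they find an independent set of size $n^{1-o(1)}$, where $n$ is the number of vertices. Very recently, Bierbaumer and Buci\'c \cite{bierbaumerbucic} reduced the loss from $n^{o(1)}$ to a power of $\log n$. Our main result removes the loss altogether.

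\begin{theorem}[Theorem \ref{mainthm}]\label{intromainthm}
    For every forest $F$, there is $a=a(F)\in\N^+$ such that every $F$-free graph with $n$ vertices and clique number at most $k$ has an independent set of size at least $n/2^{a^k}$.
\end{theorem}

The constant $a$ can be read off from the proof. No graph other than a forest has this property (Proposition \ref{onlyforests}).

Our proof has parallels with the direct analysis of fibres by which Tong \cite{tong} treats $(k,1)$-semi-equations. (These are relations whose bipartite graphs omit an induced subdivided star, as observed by Chernikov and Starchenko \cite{onebased}.) To obtain Zarankiewicz bounds, Tong fixes a scale for the sizes of the fibres, and shows by counting that the fibres at this scale fall into simple pieces with bounded overlap. To obtain the strong Erd\H{o}s--Hajnal property, he restricts to extremal fibres, inside which the parameter $k$ drops. We work with the adjacency relation of a graph, whose fibres are the neighbourhoods. We find a scale at which every neighbourhood is covered by boundedly many pieces and some neighbourhood needs many of them. The clique number drops inside this extremal neighbourhood, and a count of overlaps lets us attach many trees to it, with no edges between different trees.

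Summing over all scales costs a logarithmic factor in \cite{tong}, which we cannot afford. We use only the extremal scale, and so we must be able to root a tree in any prescribed independent set, however small. If this is impossible, the obstructions can be arranged into a linear order, and we need a tree whose root comes first in that order. The new ingredient is an induction which carries many such orders at once, and asks only that the root should come first in sufficiently many of them.

Some other features of the proof have precedents. Growing a tree in a graph whose small sets expand goes back to Friedman and Pippenger \cite{friedmanpippenger}. Deleting non-expanding sets in order to embed an induced tree, under a bound on the maximum degree, appears in the work of Scott, Seymour, and Spirkl \cite[Section 3]{purepairs7}, and \cite{nss} also works with the maximum degree. Ordered partitions into independent sets are a familiar tool in this area; see, for example, \cite{rainbowpaths}.

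Our induction produces trees that are \textit{rainbow}, meaning that their vertices have distinct colours in a given proper colouring. This leads to a bound on the fractional chromatic number $\chi_f$, under a weaker hypothesis than $F$-freeness.

\begin{theorem}[Theorem \ref{fractionalthm}]\label{introfractionalthm}
    Let $F$ be a forest, and let $G$ be a graph with $n$ vertices and clique number at most $k$. Suppose $G$ has a proper colouring in which no induced copy of $F$ is rainbow. Then
    \[\chi_f(G)\leq 2^{a^k}\qquad\text{and}\qquad \chi(G)\leq 1+2^{a^k}\log n,\]
    where $a=a(F)$.
\end{theorem}

In particular, the fractional version of the Gy\'arf\'as--Sumner conjecture, proved for multibrooms in \cite{nss}, holds for all forests. We do not settle the Gy\'arf\'as--Sumner conjecture itself. Indeed, the hypothesis of Theorem \ref{introfractionalthm} is too weak to bound $\chi(G)$ independently of $n$, by an example of Kierstead and Trotter \cite{kiersteadtrotter} (Proposition \ref{shift}), although it suffices when $F$ is a path \cite{rainbowpaths}.

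\section{Preliminaries}
We first fix our terminology. Throughout, $\N=\{0,1,2,\dots\}$, $\N^+=\N\setminus\{0\}$, and $[m]=\{1,\dots,m\}$. Logarithms are to base $e$.

\subsection{Graphs and Hall ratios}
Graphs are finite and simple, and have at least one vertex. Let $G$ be a graph, and write $|G|:=|V(G)|$. For $v\in V(G)$, let $N(v)$ be the set of neighbours of $v$. For $W\subseteq V(G)$, let $G[W]$ be the subgraph induced on $W$, and let $\alpha(W)$ be the size of a largest independent subset of $W$. Write $\alpha(G):=\alpha(V(G))$. Say that two disjoint sets of vertices are \textit{anti-complete} if there is no edge between them.

\begin{defn}
    The \textit{Hall ratio} of $G$ is
    \[\rho(G):=\max\left\lbrace |W|/\alpha(W): \emptyset\neq W\subseteq V(G)\right\rbrace.\]
    For $\lambda\in\N^+$, say that $G$ has \textit{local Hall ratio at most $\lambda$} if $|S|\leq\lambda\alpha(S)$ for all $v\in V(G)$ and $S\subseteq N(v)$.
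\end{defn}
Upper bounds on the Hall ratio and on the local Hall ratio pass to induced subgraphs.

\subsection{Rankings}
We will need proper colourings whose colours are linearly ordered. The number of colours is never assumed to be bounded.

\begin{defn}
    A \textit{ranking} of $G$ is a map $\varphi:V(G)\to\N$ that takes different values on adjacent vertices. Given rankings $\varphi_1,\dots,\varphi_m$ of $G$, we use the following terms.
    \begin{enumerate}[(i)]
        \item A \textit{class} is a non-empty set of the form $\varphi_j^{-1}(i)$, where $j\in[m]$ and $i\in\N$.
        \item A set $U\subseteq V(G)$ is \textit{rainbow} if every $\varphi_j$ is injective on $U$.
        \item For $s\in\N^+$, an \textit{$s$-piece} is either a class or a set of at most $s$ vertices.
        \item For $D,s\in\N^+$, a set is \textit{$(D,s)$-small} if it is contained in a union of at most $D$ $s$-pieces.
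    \end{enumerate}
\end{defn}

\begin{remark}\label{rmksmall}
    The following are immediate from the definition.
    \begin{enumerate}[(i)]
        \item Classes are independent, and every vertex lies in at most $m$ classes.
        \item The union of a $(D,s)$-small set and a $(D',s)$-small set is $(D+D',s)$-small.
        \item A $(D,s)$-small set is $(D,s')$-small for all $s'\geq s$, and a $(D,s+1)$-small set is $(2D,s)$-small.
        \item A $(D,s)$-small set is covered by at most $D$ classes together with a set of at most $Ds$ vertices.
    \end{enumerate}
\end{remark}

\subsection{Rooted trees}
A \textit{rooted tree in $G$} is a pair $(U,r)$ such that $r\in U\subseteq V(G)$ and $G[U]$ is a tree; thus, trees in $G$ are always induced. Say that $(U,r)$ is \textit{rainbow} if $U$ is.

\begin{defn}
    Let $\varphi$ be a ranking of $G$. Say that a rooted tree $(U,r)$ in $G$ \textit{leads in $\varphi$} if $\varphi(r)<\varphi(u)$ for all $u\in U\setminus\{r\}$.
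\end{defn}
A tree with one vertex leads in every ranking.

\section{Linear independent sets}
This section is devoted to the following theorem. It implies Theorem \ref{intromainthm} with $a=c+1$, since every graph has a ranking.

\begin{theorem}\label{mainthm}
    For every forest $F$, there is $c=c(F)\in\N^+$ with the following property. Let $G$ be a graph with a ranking in which no induced copy of $F$ is rainbow.
    \begin{enumerate}[(i)]
        \item If $\lambda\in\N^+$ and $G$ has local Hall ratio at most $\lambda$, then $\rho(G)\leq(2\lambda)^c$.
        \item If $k\in\N^+$ and $\omega(G)\leq k$, then $\rho(G)\leq 2^{(c+1)^k}$.
    \end{enumerate}
\end{theorem}

We build trees by repeatedly joining the roots of smaller trees to a new vertex. After each step, the rankings will decide whether the new vertex or one of the old roots becomes the root. We therefore have three things to prove:
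\begin{enumerate}[(i)]
    \item whichever roots are chosen, this process eventually produces every forest;
    \item if trees can be rooted in every independent set while avoiding any small set, then many of them can be joined to one vertex;
    \item the hypothesis of (ii) can be arranged at the expense of one extra ranking.
\end{enumerate}

We start with the first of these.

\begin{defn}
    Let $b\in\N^+$. Define classes $\T^b_0,\T^b_1,\dots$ of rooted trees as follows. Let $\T^b_0$ consist of the one-vertex tree. A member of $\T^b_{h+1}$ is obtained by taking the disjoint union of $b+1$ members of $\T^b_h$, with roots $r_1,\dots,r_{b+1}$, adding a new vertex $z$ adjacent to $r_1,\dots,r_{b+1}$, and declaring any one of $z,r_1,\dots,r_{b+1}$ to be the root.
\end{defn}
Every member of $\T^b_h$ has $\sum_{i=0}^h(b+1)^i$ vertices.

\begin{lemma}\label{treelemma}
    Let $F$ be a forest with fewer than $b$ vertices. If $h\geq b^2$, then every member of $\T^b_h$ contains an induced copy of $F$.
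\end{lemma}
\begin{proof}
    Say that a vertex of a rooted tree is \textit{$l$-full} if it is the root of a complete $b$-ary tree of depth $l$ formed from itself and some of its descendants. An $(l+1)$-full vertex is $l$-full, and a vertex with $b$ children that are $l$-full is $(l+1)$-full. We show by induction on $l$ that the root of every member of $\T^b_h$ is $l$-full whenever $h\geq bl$. This is trivial for $l=0$.

    Suppose it holds for $l$. We show by induction on $i\in\{0,\dots,b\}$ that, whenever $h\geq bl+i$, the root of every $T\in\T^b_h$ has at least $i$ children that are $l$-full; the case $i=b$ is the statement for $l+1$. There is nothing to prove for $i=0$. Let $i\geq1$, and let $T$ be obtained from $T_1,\dots,T_{b+1}\in\T^b_{h-1}$ by joining their roots $r_1,\dots,r_{b+1}$ to $z$. As $h-1\geq bl$, each $r_j$ is $l$-full in $T_j$, so we are done if the root of $T$ is $z$. Otherwise, we may assume that the root is $r_1$. It has at least $i-1$ children in $T_1$ that are $l$-full. Its further child $z$ is $l$-full too, since $z$ has the $b$ children $r_2,\dots,r_{b+1}$. This completes both inductions.

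    Thus, for $h\geq b^2$, every member of $\T^b_h$ contains the complete $b$-ary tree of depth $b$, and hence every tree with at most $b$ vertices. A subtree of a tree is induced. Finally, $F$ is an induced subgraph of a tree with at most $b$ vertices: add a vertex with one neighbour in each component of $F$.
\end{proof}

Classes may be very large, so we cannot avoid them simply by deleting them. The following standard sampling argument will serve instead.

\begin{lemma}\label{selectionlemma}
    Let $C,K\in\N^+$, let $W$ be a finite set, and let $\mathcal{P}$ be a finite family of sets such that each $v\in W$ lies in at most $K$ members of $\mathcal{P}$. For each $v\in W$, let $\mathcal{L}_v\subseteq\mathcal{P}$ consist of at most $C$ sets, none of which contains $v$. Then there is $W'\subseteq W$ with
    \[|W'|\geq\frac{|W|}{2(2C)^K}\]
    such that, for all $v\in W'$, every member of $\mathcal{L}_v$ is disjoint from $W'$.
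\end{lemma}
\begin{proof}
    Select each member of $\mathcal{P}$ independently with probability $1/(2C)$. Let $W'$ be the set of $v\in W$ such that all members of $\mathcal{P}$ containing $v$ are selected and no member of $\mathcal{L}_v$ is selected. These two conditions concern disjoint subfamilies of $\mathcal{P}$, so $v\in W'$ with probability at least $(2C)^{-K}(1-\frac{1}{2C})^C\geq\frac12(2C)^{-K}$. Some outcome therefore has the required size. If $v\in W'$ and $P\in\mathcal{L}_v$, then $P$ is not selected, and so no element of $P$ lies in $W'$.
\end{proof}

Next, we choose the scale and the extremal neighbourhood.

\begin{lemma}\label{scalelemma}
    Let $D,K\in\N^+$, and let $G$ be a graph with $m<K$ rankings. Suppose $W\subseteq V(G)$ satisfies $|W|>2(2D)^K\alpha(W)$. Then there are $s\in\N^+$, $z\in W$, and $S\subseteq N(z)\cap W$ such that:
    \begin{enumerate}[(i)]
        \item $N(v)\cap W$ is $(2D,s)$-small for all $v\in W$;
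        \item $|S|\geq Ds/K$, and every class contains at most $s$ vertices of $S$.
    \end{enumerate}
\end{lemma}
\begin{proof}
    Suppose first that $N(v)\cap W$ is $(D,1)$-small for all $v\in W$. Let $\mathcal{P}$ consist of the classes and the singletons, so that every vertex lies in at most $m+1\leq K$ members of $\mathcal{P}$. For $v\in W$, choose $\mathcal{L}_v\subseteq\mathcal{P}$ of size at most $D$ that covers $N(v)\cap W$. Members of $\mathcal{P}$ are independent, so those containing $v$ contain no neighbour of $v$, and may be omitted from $\mathcal{L}_v$. The set $W'$ given by Lemma \ref{selectionlemma} is then independent, of size at least $|W|/(2(2D)^K)>\alpha(W)$, a contradiction.

    Every subset of $W$ is $(D,s)$-small once $s\geq|W|$. Hence, there is a largest $s\in\N^+$ for which $N(z)\cap W$ fails to be $(D,s)$-small for some $z\in W$; fix such a vertex $z$. For all $v\in W$, the set $N(v)\cap W$ is $(D,s+1)$-small, which gives (i) by Remark \ref{rmksmall}(iii).

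    Let $S\subseteq N(z)\cap W$ be maximal such that every class contains at most $s$ vertices of $S$. Call a class \textit{saturated} if it contains exactly $s$ vertices of $S$; there are at most $m|S|/s$ saturated classes. By maximality, every vertex of $(N(z)\cap W)\setminus S$ lies in a saturated class. Moreover, $S$ is a union of $\lceil|S|/s\rceil$ sets of size at most $s$. Since $N(z)\cap W$ is not $(D,s)$-small,
    \[D+1\leq\frac{m|S|}{s}+\left\lceil\frac{|S|}{s}\right\rceil\leq\frac{K|S|}{s}+1,\]
    which gives (ii).
\end{proof}

At this scale, few neighbourhoods can overlap a given set substantially.

\begin{lemma}\label{overlaplemma}
    Let $D,K,p,s\in\N^+$, and let $G$ be a graph with $m<K$ rankings. Let $W\subseteq V(G)$ be such that $N(v)\cap W$ is $(2D,s)$-small for all $v\in W$. Then, for every non-empty $B\subseteq W$, the set
    \[\Delta:=\{u\in W: |N(u)\cap B|\geq|B|/p\}\]
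    is $(4DKp,s)$-small.
\end{lemma}
\begin{proof}
    For each $y\in B$, cover $N(y)\cap W$ by a family $\mathcal{L}_y$ of at most $2D$ classes and a set $E_y$ of at most $2Ds$ vertices. Call a class (respectively, a vertex) \textit{popular} if it belongs to $\mathcal{L}_y$ (respectively, $E_y$) for at least $|B|/(Kp)$ vertices $y\in B$. By double counting, there are at most $2DKp$ popular classes and at most $2DKps$ popular vertices.

    Let $u\in\Delta$. For each $y\in N(u)\cap B$, either $u\in E_y$, or one of the at most $m$ classes containing $u$ belongs to $\mathcal{L}_y$. One of these at most $m+1\leq K$ alternatives occurs for at least $|B|/(Kp)$ vertices $y$. Thus, $u$ is popular or lies in a popular class, and the lemma follows.
\end{proof}

We can now state the main step. Fix $b,H,\lambda\in\N^+$. Define $g_H,\dots,g_0\in\N$ by
\[g_H:=0,\qquad g_h:=(b+2)g_{h+1}+1\quad\text{for }0\leq h<H,\]
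and set
\begin{gather*}
    K:=g_0,\qquad t:=\sum_{i=0}^H(b+1)^i,\qquad q:=(b+1)H2^K,\qquad p:=4qt,\\
    D:=\lambda K^2p,\qquad C:=7DKp,\qquad M:=4(2C)^{K+1}.
\end{gather*}
Note that $K$, $t$, $q$, and $p$ do not depend on $\lambda$.

\begin{prop}\label{mainprop}
    Let $m\in\{0,\dots,K\}$. Let $G$ be a graph with local Hall ratio at most $\lambda$ and with $|G|\geq M^{K-m}\alpha(G)$, and let $\varphi_1,\dots,\varphi_m$ be rankings of $G$. Then there are $h\in\{0,\dots,H\}$ and a rainbow rooted tree in $G$ that belongs to $\T^b_h$ and leads in $\varphi_j$ for at least $g_h$ indices $j\in[m]$.
\end{prop}

Before giving the proof, we explain how the induction works. When $m=K$, a single vertex will do; when $m$ is small, the inequality $g_h\leq m$ forces $h$ to be large. To pass from $m+1$ rankings to $m$, we repeatedly delete independent sets in which a suitable tree cannot be rooted. The order of deletion is an $(m+1)$-th ranking, and by construction no suitable tree leads in it. The induction hypothesis therefore stops the process early. In what remains, we join many trees to one vertex. The trees that we join may lead in one ranking fewer than was promised, and the join divides this number by at most $b+2$; the recurrence for $g_h$ allows for exactly these losses.

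\begin{proof}[Proof of Proposition \ref{mainprop}]
    Induct downwards on $m$. When $m=K=g_0$, take $h=0$ and any vertex of $G$. Let $m<K$, suppose the statement holds for $m+1$, and suppose for a contradiction that it fails for $G,\varphi_1,\dots,\varphi_m$. The words `class', `small', and `rainbow' refer to these $m$ rankings.

    Call a rooted tree in $G$ a \textit{candidate} if it is rainbow and, for some $h<H$, it belongs to $\T^b_h$ and leads in $\varphi_j$ for at least $g_h-1$ indices $j\in[m]$. A candidate has fewer than $t$ vertices. Say that $W\subseteq V(G)$ is \textit{rich} if, for every non-empty independent set $Z\subseteq W$ and every $(C,|Z|)$-small set $X$, there is a candidate $(U,r)$ with
    \[U\subseteq W,\qquad r\in Z,\qquad (U\setminus\{r\})\cap X=\emptyset.\]

    \begin{claim}\label{richclaim}
        There is a rich set $W\subseteq V(G)$ with $|W|\geq|G|/2$.
    \end{claim}
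    \begin{proof}[Proof of Claim]
        Suppose not. Set $W_0:=V(G)$. Given $W_i$ with $|W_i|\geq|G|/2$, choose a non-empty independent set $Z_i\subseteq W_i$ and a $(C,|Z_i|)$-small set $X_i$ witnessing that $W_i$ is not rich. Cover $X_i$ by a family $\mathcal{C}_i$ of at most $C$ classes and a set $E_i$ of at most $C|Z_i|$ vertices, and set
        \[W_{i+1}:=W_i\setminus(Z_i\cup E_i).\]
        Stop on reaching a set $W_l$ with $|W_l|<|G|/2$. The sets $Z_0,\dots,Z_{l-1}$ are pairwise disjoint, and step $i$ deletes at most $(C+1)|Z_i|\leq2C|Z_i|$ vertices. Thus, their union $Y$ satisfies $|Y|\geq|G|/(4C)$.

        For $v\in Z_i$, let $\mathcal{L}_v$ consist of the members of $\mathcal{C}_i$ that do not contain $v$. Apply Lemma \ref{selectionlemma} to $Y$ and the family of all classes. We obtain $Y'\subseteq Y$, disjoint from every member of $\mathcal{L}_v$ for all $v\in Y'$, such that
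        \[|Y'|\geq\frac{|G|}{8C(2C)^K}=\frac{|G|}{M}\geq M^{K-m-1}\alpha(G)\geq M^{K-m-1}\alpha(Y').\]
        In particular, $Y'\neq\emptyset$. Define $\psi:Y'\to\N$ by $\psi(v):=i$ for $v\in Z_i$. As each $Z_i$ is independent, $\psi$ is a ranking of $G[Y']$.

        Apply the induction hypothesis to $G[Y']$, with the restrictions of $\varphi_1,\dots,\varphi_m$ and the ranking $\psi$. This gives $h\leq H$ and a rainbow rooted tree $(U,r)$ in $G[Y']$ that belongs to $\T^b_h$ and leads in at least $g_h$ of these $m+1$ rankings. By our assumption on $G$, it leads in fewer than $g_h$ of the first $m$. It follows that $h<H$, that $(U,r)$ is a candidate, and that $(U,r)$ leads in $\psi$.

        Let $i:=\psi(r)$, so $r\in Z_i$. Every $u\in U\setminus\{r\}$ has $\psi(u)>i$, and hence lies in $W_{i+1}\subseteq W_i\setminus E_i$. Such a vertex $u$ lies in no member of $\mathcal{C}_i$ containing $r$, because $U$ is rainbow. It lies in no other member of $\mathcal{C}_i$ either, because these form $\mathcal{L}_r$ and $r,u\in Y'$. Therefore, $U\subseteq W_i$ and $(U\setminus\{r\})\cap X_i=\emptyset$, contrary to the choice of $Z_i$ and $X_i$.
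    \end{proof}

    Fix $W$ as in Claim \ref{richclaim}.

    \begin{claim}\label{joinclaim}
        There are a vertex $z$ and candidates $(U_1,r_1),\dots,(U_q,r_q)$ such that:
        \begin{enumerate}[(i)]
            \item $U_1,\dots,U_q$ are pairwise disjoint and pairwise anti-complete;
            \item $z\notin U_i$ and $N(z)\cap U_i=\{r_i\}$ for all $i\in[q]$;
            \item $\{z\}\cup U_1\cup\dots\cup U_q$ is rainbow.
        \end{enumerate}
    \end{claim}
    \begin{proof}[Proof of Claim]
        Since $m<K$, we have $|W|\geq M\alpha(G)/2>2(2D)^K\alpha(W)$. Let $s$, $z$, and $S$ be given by Lemma \ref{scalelemma}. As $G$ has local Hall ratio at most $\lambda$, there is an independent set $B\subseteq S\subseteq N(z)\cap W$ with
        \[|B|\geq\frac{Ds}{\lambda K}=Kps.\]
        Every class contains at most $s$ vertices of $B$. Let $\Delta$ be the set of vertices in $W$ with at least $|B|/p$ neighbours in $B$. By Lemma \ref{overlaplemma}, $\Delta$ is $(4DKp,s)$-small.

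        We choose the candidates one at a time, so that those chosen so far satisfy (i)--(iii), and additionally
        \[r_i\in B,\qquad U_i\subseteq W\setminus\Delta.\]
        Let $i\in[q]$, suppose the first $i-1$ candidates have been chosen, and let $Q:=U_1\cup\dots\cup U_{i-1}$. Then $|Q|+1\leq qt=p/4$. For $u\in W$, let $\Gamma(u)$ be the union of $\{u\}$, $N(u)\cap W$, and the classes containing $u$. Set
        \[Z:=B\setminus\bigcup_{u\in Q}\Gamma(u),\qquad X:=\Delta\cup\Gamma(z)\cup\bigcup_{u\in Q}\Gamma(u).\]

        For $u\in Q$, we have $u\notin\Delta$, and so
        \[|\Gamma(u)\cap B|\leq1+\frac{|B|}{p}+ms\leq\frac{|B|}{p}+Ks\leq\frac{2|B|}{p}.\]
        Hence, $|Z|\geq|B|/2\geq s$. Each $\Gamma(u)$ is $(2D+K,s)$-small, and
        \[4DKp+(|Q|+1)(2D+K)\leq 7DKp=C,\]
        so $X$ is $(C,s)$-small, and therefore $(C,|Z|)$-small. As $Z$ is independent and $W$ is rich, there is a candidate $(U_i,r_i)$ with $U_i\subseteq W$, $r_i\in Z$, and $(U_i\setminus\{r_i\})\cap X=\emptyset$.

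        We check the required properties. The root $r_i$ has no neighbour in $B$, so $r_i\notin\Delta$; thus, $U_i\cap\Delta=\emptyset$. No vertex of $U_i$ lies in $\Gamma(u)$ for any $u\in Q$, so $U_i$ is disjoint from $Q$, is anti-complete to $Q$, and meets no class that meets $Q$. The vertices of $U_i\setminus\{r_i\}$ lie outside $\Gamma(z)$, so they differ from $z$, are non-adjacent to $z$, and share no class with $z$. Finally, $r_i$ is adjacent to $z$, and so it too differs from $z$ and shares no class with $z$. Since $U_i$ is itself rainbow, (i)--(iii) continue to hold.
    \end{proof}

    For $i\in[q]$, let $h_i<H$ be such that $(U_i,r_i)$ belongs to $\T^b_{h_i}$, and let $J_i$ be the set of $j\in[m]$ such that $(U_i,r_i)$ leads in $\varphi_j$. There are at most $H2^K=q/(b+1)$ possibilities for $(h_i,J_i)$. After relabelling, we may assume that this pair has the same value $(h,J)$ for all $i\in[b+1]$. By the definition of a candidate,
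    \[|J|\geq g_h-1=(b+2)g_{h+1}.\]

    Let $U:=\{z\}\cup U_1\cup\dots\cup U_{b+1}$ and $R:=\{z,r_1,\dots,r_{b+1}\}$. By Claim \ref{joinclaim}, for every $r\in R$, the pair $(U,r)$ is a rainbow rooted tree in $G$ that belongs to $\T^b_{h+1}$. Let $j\in J$. As $U$ is rainbow, $\varphi_j$ attains its minimum on $U$ at a unique vertex. This vertex lies in $R$, because $(U_i,r_i)$ leads in $\varphi_j$ for all $i\in[b+1]$. Since $|R|=b+2$, there is $r\in R$ such that $(U,r)$ leads in $\varphi_j$ for at least $g_{h+1}$ indices $j$. This contradicts our assumption on $G$.
\end{proof}

Theorem \ref{mainthm} follows from the case of a single ranking.

\begin{proof}[Proof of Theorem \ref{mainthm}]
    Take $b:=|F|+1$ and $H:=b^2+1$, and define $K$ and $p$ as above. Choose $c\in\N^+$ such that
    \[2^c\geq4^K(14K^3p^2)^{K(K+1)}.\]
    Then $c$ depends only on $F$, and $c\geq K(K+1)$. For every $\lambda\in\N^+$, the corresponding value of $M$ satisfies
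    \[M^K=4^K(14K^3p^2\lambda)^{K(K+1)}\leq(2\lambda)^c.\]

    For (i), suppose $\rho(G)>(2\lambda)^c$, so some non-empty $W\subseteq V(G)$ has $|W|\geq M^{K-1}\alpha(W)$. Apply Proposition \ref{mainprop} to $G[W]$, with $m=1$ and the given ranking. We obtain a rainbow rooted tree in $G$ that belongs to $\T^b_h$, for some $h$ with $g_h\leq1$. As $g_h\geq b+3$ for all $h\leq H-2$, we have $h\geq H-1=b^2$. By Lemma \ref{treelemma}, this tree contains an induced copy of $F$. That copy is induced in $G$ and rainbow, a contradiction.

    For (ii), induct on $k$. When $k=1$, $G$ has no edges and $\rho(G)=1$. Let $k\geq2$. For every $v\in V(G)$ with $N(v)\neq\emptyset$, the graph $G[N(v)]$ has clique number at most $k-1$ and has no rainbow induced copy of $F$. By the induction hypothesis, $G$ has local Hall ratio at most $2^{(c+1)^{k-1}}$. Thus, by (i),
    \[\rho(G)\leq2^{c+c(c+1)^{k-1}}\leq2^{(c+1)^k}.\qedhere\]
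\end{proof}

Together with the following well-known observation, Theorem \ref{intromainthm} characterises forests.

\begin{prop}\label{onlyforests}
    If $F$ is not a forest, then for all $\varepsilon>0$, there is a triangle-free $F$-free graph $G$ with $\alpha(G)<\varepsilon|G|$.
\end{prop}
\begin{proof}
    By \cite{erdos}, there is a graph $G$ of girth greater than $|F|\geq3$ with $\alpha(G)<\varepsilon|G|$. As $F$ contains a cycle of length at most $|F|$, this graph is $F$-free.
\end{proof}

\section{Fractional Gy\'arf\'as--Sumner}
We now turn from independent sets to colourings.

\begin{defn}
    A \textit{fractional colouring} of a graph $G$ assigns a non-negative real weight to each independent set, so that the sets containing any given vertex have total weight at least $1$. The \textit{fractional chromatic number} $\chi_f(G)$ is the least total weight of a fractional colouring.
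\end{defn}

We always have $\rho(G)\leq\chi_f(G)\leq\chi(G)$. For $w:V(G)\to\N$ and $W\subseteq V(G)$, write $w(W):=\sum_{v\in W}w(v)$. The following is a standard consequence of linear programming duality; see \cite{fractionalbook}.

\begin{fact}\label{duality}
    Let $G$ be a graph and let $x\geq1$. Then $\chi_f(G)\leq x$ if and only if, for every non-zero $w:V(G)\to\N$, there is an independent set $I$ with $w(I)\geq w(V(G))/x$.
\end{fact}

Because Theorem \ref{mainthm} only excludes rainbow copies of $F$, it applies directly to weighted graphs.

\begin{theorem}\label{fractionalthm}
    Let $F$ be a forest, let $c=c(F)$ be as in Theorem \ref{mainthm}, let $k\in\N^+$, and let $x:=2^{(c+1)^k}$. Suppose $G$ is a graph with $\omega(G)\leq k$, and $\varphi$ is a ranking of $G$ in which no induced copy of $F$ is rainbow. Then
    \[\chi_f(G)\leq x\qquad\text{and}\qquad\chi(G)\leq1+x\log|G|.\]
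\end{theorem}
\begin{proof}
    Let $w:V(G)\to\N$ be non-zero. Let $G'$ be the graph on $\{(v,i):v\in V(G),\,i\in[w(v)]\}$ in which $(u,i)$ and $(v,j)$ are adjacent if and only if $u$ and $v$ are adjacent in $G$. Then $\omega(G')\leq k$, and $(v,i)\mapsto\varphi(v)$ is a ranking of $G'$. The projection $(v,i)\mapsto v$ is injective on every rainbow set, so it would map a rainbow induced copy of $F$ in $G'$ to one in $G$. Hence, there is no such copy in $G'$, and Theorem \ref{mainthm} gives an independent set in $G'$ of size at least $|G'|/x=w(V(G))/x$. Its projection is an independent set $I$ in $G$ with $w(I)\geq w(V(G))/x$. By Fact \ref{duality}, $\chi_f(G)\leq x$.

    For the second bound, repeatedly remove a largest independent set from $G$. Since $\rho(G)\leq x$, at most $(1-1/x)^j|G|\leq e^{-j/x}|G|$ vertices remain after $j$ steps. Thus, none remain after $1+\lfloor x\log|G|\rfloor$ steps.
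\end{proof}

The dependence on $|G|$ in the second bound cannot be removed under this hypothesis. We recall the example of Kierstead and Trotter \cite{kiersteadtrotter}.

\begin{prop}\label{shift}
    There are triangle-free graphs of arbitrarily large chromatic number, each having a ranking in which no copy of $K_{1,3}$ is rainbow.
\end{prop}
\begin{proof}
    Let $G_n$ be the graph whose vertices are the increasing triples from $[n]$, with an edge between $(i_1,i_2,i_3)$ and $(i_2,i_3,i_4)$ whenever $i_1<i_2<i_3<i_4$. Adjacent vertices have different first coordinates. In a triangle, the two neighbours of the vertex with the least first coordinate would have equal first coordinates, so $G_n$ is triangle-free. By Ramsey's theorem for triples, $\chi(G_n)\to\infty$ as $n\to\infty$.

    The middle coordinate is a ranking of $G_n$. On the neighbours of $(i_1,i_2,i_3)$, it takes only the values $i_1$ and $i_3$, so no copy of $K_{1,3}$ is rainbow.
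\end{proof}

\end{document}
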